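\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\SO}[1]{\mathsf{SO}(#1)}
\newcommand{\SU}[1]{\mathsf{SU}(#1)}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Riemannian quotients of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The metric quotients of subsets of Hilbert space are characterized by the tree
comparisons of Lebedeva, Petrunin and Zolotov. We show that a complete
Riemannian manifold in this class is real analytic, has an entire Grauert tube
and, if closed and simply connected, is rationally elliptic. We deduce that the
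bipolar comparisons do not imply the other ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a metric space and let $T$ be a finite tree whose vertices are
labeled by points of $X$, repetitions being allowed. A \emph{model} for $T$
assigns a point of a Hilbert space to each vertex, so that the distance between
any two of these points is at least the distance between the corresponding
labels, with equality for adjacent vertices. Following~\cite{LPZ}, we say that
$X$ \emph{satisfies all tree comparisons} if every labeled tree has a model. It
was proved there that a separable space has this property exactly when it is the
base of a submetry defined on a subset of a Hilbert space. For this reason we
will call such a space a \emph{Hilbert quotient}.

Hilbert quotients have nonnegative curvature, and they include all biquotients
of compact Lie groups with bi-invariant metrics. It is an open problem to
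describe the Riemannian manifolds among them. To our knowledge, all restrictions
found so far come from \emph{bipolar} trees, those with an edge that meets every
other edge, and it has not been decided whether larger trees impose anything
new. They do, as our main result shows.

\begin{thm}\label{main}
Let $M$ be a connected, complete, smooth Riemannian manifold of dimension~$n$
which is a Hilbert quotient. Then:
\begin{itemize}
\item[(i)] the metric is real analytic in normal coordinates;
\item[(ii)] $M$ has an entire Grauert tube (cf.~subsection~\ref{tubes});
\item[(iii)] for every $x\in M$, the map $\exp_x$ is $1$-Lipschitz on the whole
of $T_xM$.
\end{itemize}
If in addition $M$ is closed, then:
\begin{itemize}
\item[(iv)] the geodesic flow has zero topological entropy;
\item[(v)] in case $M$ is simply connected, there is $C>0$ such that
\[ \sum_{i\leq k}\dim H_i(\Omega M;\mathbb F)\leq Ck^n \]
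for all $k\geq1$ and all fields $\mathbb F$; in particular, $M$ is rationally
elliptic.
\end{itemize}
\end{thm}

Part~(v) is Bott's ellipticity conjecture for this class of manifolds. In the
presence of enough symmetry, the same method gives a complete answer.

\begin{thm}\label{sym}
Consider a complete metric of one of the following kinds:
\begin{itemize}
\item[(a)] an $\SO n$-invariant metric on $S^n$ or $\R^n$, where $n\geq2$;
\item[(b)] a metric on $S^3\subset\C^2$ invariant under the standard $2$-torus;
\item[(c)] a left-invariant metric on $\SU2$.
\end{itemize}
It is a Hilbert quotient if and only if it is isometric to a Cheeger deformation
(cf.~subsection~\ref{cheeger}) of a round sphere or of Euclidean space.
\end{thm}

\begin{cor}\label{bipolar}
Arbitrarily close to the round metric of $S^2$ in the $C^\infty$-topology, there
are real analytic metrics for which every bipolar tree has a model, but which
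are not Hilbert quotients.
\end{cor}

\begin{cor}\label{low}
A closed simply connected Riemannian manifold of dimension four (resp.~five)
which is a Hilbert quotient is homeomorphic (resp.~diffeomorphic) to a
biquotient.
\end{cor}

These results connect two lines of earlier work. On the metric side, it was
shown in~\cite{LPZ} that one particular bipolar comparison implies the
Ma--Trudinger--Wang condition and the convexity of the injectivity domains.
Lebedeva~\cite{Le} proved that another one forces a manifold with a flat open
subset to be flat. Her theorem is the closest precedent for part~(i), but
bipolar trees cannot yield analyticity, in view of
Proposition~\ref{nearly-round} below.

On the complex side, Grauert tubes go back to~\cite{GS,LS}. The known entire
tubes come from compact Lie groups by taking quotients~\cite{Sz,Ag}, and
Chen~\cite{Ch} proved that closed simply connected manifolds with an entire tube
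are rationally elliptic. Entire tubes over surfaces of revolution were determined
by Sz\H oke~\cite{Sz}, and those over $\SU2$ were studied in~\cite{ABI}; the
proof of Theorem~\ref{sym} extends Sz\H oke's argument to cohomogeneity one. The
new point in Theorem~\ref{main} is that analyticity and the complex structure
follow from inequalities between distances alone, with no group and no
regularity of the quotient map at hand.

The proof compares Jacobi fields of $M$ with those of the Hilbert space, as in
Wilking's transversal Jacobi equation~\cite{Wi}. Along a lifted geodesic, the
inner products between the horizontal spaces at different times are given by the
differential of the exponential map of $M$. This differential is therefore a
positive semidefinite kernel, and L\"owner's theorem on monotone matrix functions
applies. We do not obtain a classification in general: it remains open whether
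every Riemannian Hilbert quotient is a quotient of the product of a compact Lie
group and a Euclidean space.

\section{Preliminaries}

\subsection{Tree comparisons and submetries}\label{trees}
A map is a \emph{submetry} if it takes each open ball onto the open ball of the
same radius around the image of its center. A model for a tree with $N$ vertices
can be moved into $\R^N$ with one vertex at the origin. Hence a limit of labelings
which have models again has a model. A labeled tree in the base of a submetry can
be lifted edge by edge with an arbitrarily small error in the lengths, so the
base of a submetry from a Hilbert quotient is a Hilbert quotient. Taking direct
sums of models, we see that products of Hilbert quotients are Hilbert quotients.

We need the following form of the theorem of~\cite{LPZ} quoted in the
introduction.

\begin{lem}\label{presentation}
Let $X$ be a nonempty Hilbert quotient. Then there are a nonempty subset $Q$ of a
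Hilbert space $\HH$, possibly non-separable, and a $1$-Lipschitz map
$\sigma:Q\to X$ with the following property: for all $q\in Q$ and $x\in X$, there
is $q'\in\sigma^{-1}(x)$ with $|q-q'|=d(\sigma(q),x)$.
\end{lem}

\begin{proof}
Fix $x_0\in X$. Consider the infinite tree whose vertices are the finite
sequences $(x_0,\ldots,x_k)$ in $X$, each one labeled by its last term and joined
to its extensions by one term. For each finite subtree containing the root
$(x_0)$, choose a model which takes the root to the origin. The norm of the point
assigned to $(x_0,\ldots,x_k)$ is at most $\sum d(x_{i-1},x_i)$. By Tychonoff's
theorem, a subnet of the Gram matrices of these models converges entrywise. The
limit is a positive semidefinite kernel on the set of all vertices, and it defines
a model for the infinite tree in some Hilbert space. Let $Q$ be its image. Two
vertices with the same image have the same label, so the labels define the
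required map~$\sigma$.
\end{proof}

\subsection{Jacobi fields}\label{jacobi}
Let $\gamma$ be a geodesic of constant speed in a complete Riemannian manifold.
We identify the tangent spaces along $\gamma$ by parallel transport, and put
\[ K(s,t)=d(\exp_{\gamma(t)})_{(s-t)\gamma'(t)}:
T_{\gamma(t)}M\to T_{\gamma(s)}M. \]
Thus $s\mapsto(s-t)K(s,t)$ is the matrix solution of the Jacobi equation which
vanishes at $t$ and has derivative $I$ there. Difference quotients will be read as
derivatives when $s=t$.

\begin{lem}\label{quotient}
Let $Y$ be a matrix solution of the Jacobi equation such that $Y^*Y'$ is
symmetric and $Y$ is invertible on $(-r,r)$. Let $Z$ be the solution with
$Z(0)=0$ and $Y(0)^*Z'(0)=I$, and set $f=Y^{-1}Z$. Then, on $(-r,r)$, the matrix
$f$ is symmetric, $f'=(Y^*Y)^{-1}$ and
\[ K(s,t)=Y(s)\,\frac{f(s)-f(t)}{s-t}\,Y(t)^*. \]
The same holds for solutions with values in $\gamma'^\perp$, with $K$ restricted
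to $\gamma'^\perp$.
\end{lem}

\begin{proof}
The Wronskian $Y^*Z'-Y'^*Z$ is constant, hence equal to $I$. Using
$Y^*Y'=Y'^*Y$, we get
\[ Y^*Yf'=Y^*Z'-Y^*Y'Y^{-1}Z=I. \]
Since $f(0)=0$, it follows that $f$ is symmetric. For fixed $t$, the function
\[ s\mapsto Y(s)(f(s)-f(t))Y(t)^*=Z(s)Y(t)^*-Y(s)f(t)Y(t)^* \]
solves the Jacobi equation. It vanishes at $t$, with derivative $Yf'Y^*=I$.
\end{proof}

For the geodesic $\gamma(t)=\exp(tv)$ and the initial conditions $Y(0)=I$,
$Y'(0)=0$, we denote these matrices by $Y_v$, $Z_v$ and $f_v$. Note that
$f_v'(0)=I$, that $Z_v(1)=d\exp_v$, and that
\begin{equation}\label{scaling}
f_v(t)=t\,f_{tv}(1).
\end{equation}

\subsection{L\"owner's theorem}\label{loewner}
We recall two classical results; see~\cite{Lo,Do} and \cite[Ch.~V]{Bh}.

\begin{thm}[L\"owner]\label{loewner-thm}
Let $\phi:(-r,r)\to\R$ be of class $C^1$ with $\phi(0)=0$. Assume that the matrix
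\[ \left(\frac{\phi(t_i)-\phi(t_j)}{t_i-t_j}\right)_{i,j} \]
is positive semidefinite for every finite set of points $t_i\in(-r,r)$. Then there
is a positive measure $\mu$ on $[-1/r,1/r]$, of total mass $\phi'(0)$, such that
\[ \phi(t)=\int\frac{t}{1-\lambda t}\,d\mu(\lambda). \]
\end{thm}

This formula extends $\phi$ holomorphically to
\[ \Omega_r=\C\setminus\{t\in\R:|t|\geq r\}. \]
If $\phi'(0)>0$, the extension maps the open upper half-plane $\C_+$ into itself.

The second result is a case of Nevanlinna's representation. If $\phi$ is
meromorphic on $\C$, real on the real axis and maps $\C_+$ into itself, then its
poles $t_k$ are real and
\begin{equation}\label{nevanlinna}
\phi'(t)=b+\sum_k\frac{c_k}{(t-t_k)^2},
\end{equation}
where $c_k>0$ and $b=\lim_{y\to+\infty}\phi(iy)/(iy)\geq0$.

\subsection{Grauert tubes}\label{tubes}
A complex structure on $TM$ is called \emph{adapted} if the map
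\[ \C\to TM,\qquad s+it\mapsto t\gamma'(s) \]
is holomorphic for every geodesic $\gamma$. If $M$ is real analytic, such a
structure exists near the zero section~\cite{GS,LS}. One says that $M$ has an
\emph{entire Grauert tube} if it exists on all of $TM$.

\section{Some examples}

Here we describe the manifolds that occur in Theorem~\ref{sym} and in
Corollary~\ref{bipolar}.

\subsection{Biquotients and Cheeger deformations}\label{cheeger}
A compact connected Lie group with a bi-invariant metric is the base of a
Riemannian submersion from a Hilbert space~\cite{TT}. By subsection~\ref{trees},
all its quotients by closed groups of isometries are Hilbert quotients, as
observed in~\cite{LPZ}. In particular, round spheres are.

Let $G$ be a compact connected group or a vector group, possibly trivial, with a
bi-invariant metric, and let it act isometrically on $M$. The associated
\emph{Cheeger deformation} is the quotient metric on $(M\times G)/G\cong M$. Its
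dual metric is obtained from that of $M$ by adding $\sum X_i\otimes X_i$, where
the $X_i$ are the Killing fields induced by an orthonormal basis of the Lie
algebra. A Cheeger deformation of a Hilbert quotient is a Hilbert quotient.

Deforming $\R^n$, or the sphere $S^n$ of radius $\rho$, by $\SO n$, we obtain the
metrics $dt^2+\varphi(t)^2g_{S^{n-1}}$ with
\begin{equation}\label{rot}
\frac1{\varphi(t)^2}=\beta+\frac1{t^2}\qquad\text{or}\qquad
\frac1{\varphi(t)^2}=\beta+\frac1{\rho^2\sin^2(t/\rho)},
\end{equation}
for all $\beta\geq0$. Let $e_1$, $e_2$ be the standard generators of the Lie
algebra of the $2$-torus. Deforming the $3$-sphere of radius $\rho$ by vector
groups that act through this torus, we obtain the metrics $dt^2+P(t)$ with
\begin{equation}\label{tor}
P(t)^{-1}=B+\frac{e_1\otimes e_1}{\rho^2\sin^2(t/\rho)}
+\frac{e_2\otimes e_2}{\rho^2\cos^2(t/\rho)},
\end{equation}
for all positive semidefinite $B$.

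\subsection{Nearly round two-spheres}\label{near}
Let $I_x\subset T_xM$ denote the open injectivity domain at~$x$. For every smooth
metric on $M=S^2$ sufficiently close to the round one in the $C^4$-topology, the
curvature is positive and the following hold:
\begin{itemize}
\item[(FR)] every $I_x$ is convex (Figalli and Rifford~\cite{FR});
\item[(DG)] for all $x\in M$ and $\xi\in T_xM$, the function
\[ w\mapsto\Hess_x\bigl(d^2(\cdot,\exp_xw)\bigr)(\xi,\xi) \]
has negative semidefinite Hessian on $I_x$ (Delano\"e and Ge~\cite{DG}).
\end{itemize}
Property (DG) is the nonnegativity of the cross-curvature in the sense
of~\cite{KM}. The link between these two properties and bipolar trees comes
from~\cite{LPZ}, and the convexity argument below from~\cite{KM}. We give the
details of what we need.

\begin{prop}\label{nearly-round}
For such a metric on $S^2$, every labeled bipolar tree has a model.
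\end{prop}

\begin{proof}
We first claim that, for all $x$, $z\in M$, the function
\[ h(v)=|v|^2-d^2(\exp_xv,z) \]
is convex on $I_x$. It is locally semiconvex, since $d^2(\cdot,z)$ is semiconcave.
So it suffices to show that its Hessian is nonnegative at each $v$ for which
$y=\exp_xv$ is not a cut point of $z$, as these $v$ have full measure.

Fix $a\in T_xM$, put $c(t)=\exp_x(v+ta)$ and define, for $w\in I_y$,
\[ \psi(w)=\frac{d^2}{dt^2}\Big|_{t=0}
\Bigl(|v+ta|^2-d^2(c(t),\exp_yw)\Bigr). \]
The acceleration of $c$ contributes a term which is linear in $w$, so $\psi$ is
convex by (FR) and (DG). It vanishes at $w_0=\log_yx$, because
$d(c(t),x)=|v+ta|$. Its differential also vanishes at $w_0$, because the gradient
of $d^2(c(t),\cdot)$ at $x$ is $-2(v+ta)$, which is affine in $t$. Hence
$\psi\geq0$, and the claim follows by taking $w=\log_yz$.

Now consider a bipolar tree with central edge labeled $x$, $y$. Let the other
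neighbors of these two vertices be labeled $x_i$ and $z_j$, respectively. By
subsection~\ref{trees}, we may assume that adjacent labels are not cut points of
each other. Put
\[ v=\log_xy,\qquad v_i=\log_xx_i,\qquad w_j=\log_yz_j,\qquad E=d(\exp_x)_v. \]
Rauch's theorem gives $\|E\|\leq1$. Thus there are linear isometric embeddings $U$
of $T_xM$ and $U'$ of $T_yM$ into a Euclidean space such that $U'^*U=E$. Assign to
$x$, $y$, $x_i$, $z_j$ the points
\[ 0,\qquad Uv,\qquad Uv_i,\qquad Uv+U'w_j. \]
The edges have the correct lengths. The required inequalities among $x$, $y$ and
the $x_i$, and among $y$ and the $z_j$, hold because the exponential maps are
$1$-Lipschitz on the injectivity domains. For the remaining pairs, apply the claim
to $z=z_j$. For $a\in I_x$, the inequality $h(a)\geq h(v)+dh_v(a-v)$ reads
\[ d^2(\exp_xa,z_j)\leq|a-v|^2+|w_j|^2-2\langle w_j,E(a-v)\rangle
=|Ua-Uv-U'w_j|^2. \]
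It remains to take $a=0$ and $a=v_i$.
\end{proof}

\section{Main result}

In this section, up to subsection~\ref{cohom1}, $M$ is as in Theorem~\ref{main}
and $\sigma:Q\to M$ is a map given by Lemma~\ref{presentation}.

\subsection{Horizontal subspaces}\label{horizontal}
Although $Q$ is a priori an arbitrary set, it contains an affine copy of the
tangent space of $M$ through each of its points. For submetries between Riemannian
manifolds, compare~\cite{BG}.

\begin{lem}\label{lift}
Let $q\in Q$ and $x=\sigma(q)$. There is a linear isometric embedding
$U_q:T_xM\to\HH$ with the following properties.
\begin{itemize}
\item[(a)] For all $v\in T_xM$, we have $q+U_qv\in Q$ and
$\sigma(q+U_qv)=\exp_xv$.
\item[(b)] If $\gamma(t)=\exp_x(tv)$ and $q(t)=q+tU_qv$, then
$U_{q(t)}\gamma'(t)=U_qv$ for all $t\in\R$.
\item[(c)] As $q'\to q$ in $Q$, we have
$\log_x\sigma(q')=U_q^*(q'-q)+O(|q'-q|^2)$.
\end{itemize}
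\end{lem}

\begin{proof}
Call $r>0$ \emph{admissible} at $x$ if it is less than the injectivity radius at
$x$ and all geodesics of length $2r$ with midpoint $x$ are minimizing. On a compact
subset of $M$, one can choose a single admissible $r$. For $0<|v|\leq r$, call
$q'\in Q$ a \emph{lift} of $v$ at $q$ if $\sigma(q')=\exp_xv$ and $|q'-q|=|v|$.
Lifts exist by Lemma~\ref{presentation}.

Let $u$ be a unit vector and let $s$, $t\in(0,r]$. If $q'$ is a lift of $su$ and
$q''$ is a lift of $-tu$, then $|q'-q''|\geq s+t$. Equality must hold in the
triangle inequality, so
\[ \frac{q'-q}s=-\frac{q''-q}t. \]
Hence there is a unit vector $U_qu$ such that $q+sU_qu$ is the only lift of $su$
for each $s\in(0,r]$, and $U_q(-u)=-U_qu$. Extend $U_q$ homogeneously to $T_xM$.
Since $\sigma$ is $1$-Lipschitz,
\[ |U_qv-U_qw|\geq\lim_{\epsilon\to0+}
\frac{d(\exp_x\epsilon v,\exp_x\epsilon w)}\epsilon=|v-w|. \]
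Thus $\langle U_qv,U_qw\rangle\leq\langle v,w\rangle$, and replacing $w$ by $-w$
we get equality. A map which preserves inner products is a linear isometric
embedding.

To prove (a) and (b), we may assume $|v|=1$. Put $e=U_qv$. Suppose that
$q+te\in Q$ lies over $\gamma(t)$ for all $t\in[0,\tau]$, where $\tau>0$; this is
true for $\tau=r$. For small $s>0$, the point $q+(\tau-s)e$ is then a lift of
$-s\gamma'(\tau)$ at $q+\tau e$. Therefore $U_{q+\tau e}\gamma'(\tau)=e$, and the
supposition holds on $[0,\tau+r']$ whenever $r'$ is admissible at $\gamma(\tau)$.
As $r'$ can be chosen uniformly for bounded $\tau$, it holds on $[0,\infty)$.
Negative times are handled by using $-v$.

For (c), put $z=q'-q$ and $w=\log_x\sigma(q')$, so that $|w|\leq|z|$. Uniformly
over the vectors $v$ of length $r$, we have
\[ d^2(\exp_xv,\exp_xw)=r^2-2\langle v,w\rangle+O(|w|^2). \]
The left-hand side is at most
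$|U_qv-z|^2=r^2-2\langle v,U_q^*z\rangle+|z|^2$. So there is a constant $C$ such
that $\langle v,U_q^*z-w\rangle\leq C|z|^2$ for all these $v$, and (c) follows.
\end{proof}

By (a), the map $\exp_x$ is the composition of an isometric embedding with the
$1$-Lipschitz map $\sigma$. This proves part~(iii) of Theorem~\ref{main}.

\subsection{Positivity}\label{positivity}
The next proposition is the key to the rest of the proof.

\begin{prop}\label{kernel}
Along every geodesic $\gamma$ of $M$, there are linear isometric embeddings
$U_t:T_{\gamma(t)}M\to\HH$ such that
\[ K(s,t)=U_s^*U_t\qquad\text{for all $s$, $t\in\R$.} \]
\end{prop}

\begin{proof}
Let $q\in Q$, $x=\sigma(q)$, $v\in T_xM$ and $q'=q+U_qv$. For $w\in T_xM$, the
point $q'+\epsilon U_qw$ belongs to $Q$ and lies over $\exp_x(v+\epsilon w)$.
Applying Lemma~\ref{lift}(c) at $q'$ and letting $\epsilon\to0$, we find
\begin{equation}\label{dexp}
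d(\exp_x)_v=U_{q'}^*U_q.
\end{equation}
Now choose $q$ over $\gamma(0)$, and put $q(t)=q+tU_q\gamma'(0)$ and
$U_t=U_{q(t)}$. By Lemma~\ref{lift}(b), we have
$q(s)=q(t)+U_t\bigl((s-t)\gamma'(t)\bigr)$. The result follows from~(\ref{dexp}),
applied to the points $q(t)$ and $q(s)$.
\end{proof}

Let $Y$, $f$ and $r$ be as in Lemma~\ref{quotient}, and let $a$ be a vector. For
$s$, $t\in(-r,r)$, we obtain
\[ \frac{\langle f(s)a,a\rangle-\langle f(t)a,a\rangle}{s-t}
=\bigl\langle U_s(Y(s)^*)^{-1}a,\,U_t(Y(t)^*)^{-1}a\bigr\rangle. \]
The right-hand side is a Gram kernel, so Theorem~\ref{loewner-thm} applies. It
gives a positive measure $\mu_a$ on $[-1/r,1/r]$, of total mass
$\langle f'(0)a,a\rangle$, such that
\begin{equation}\label{pick}
\langle f(t)a,a\rangle=\int\frac t{1-\lambda t}\,d\mu_a(\lambda).
\end{equation}
By polarization, $f$ extends to a holomorphic function on $\Omega_r$ with values
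in complex symmetric matrices, and $\Ima f$ is positive definite on $\C_+$.

\subsection{Analyticity}\label{analytic}
Fix $x\in M$, and choose $r>0$ such that $Y_u(t)$ is invertible for all unit
vectors $u\in T_xM$ and $|t|<r$. Then $\Phi(v)=f_v(1)$ is a smooth function on
the ball $|v|<r$ in $T_xM$, with values in symmetric matrices, and $\Phi(0)=I$.
Let $\Phi_k$ be the homogeneous term of degree $k$ in its Taylor series at~$0$.

For a unit vector $u$, the measure $\mu_a$ associated with $f_u$ has mass
$|a|^2$. By (\ref{scaling}) and~(\ref{pick}),
\[ \langle\Phi(tu)a,a\rangle=\sum_{k\geq0}t^k\int\lambda^k\,d\mu_a(\lambda)
\qquad\text{for $|t|<r$.} \]
Consequently
\[ \Phi(v)=\sum_{k\geq0}\Phi_k(v)\quad\text{for $|v|<r$},\qquad
\|\Phi_k(v)\|\leq(|v|/r)^k. \]
By the polarization formula, the symmetric $k$-linear map which defines $\Phi_k$
has norm at most $(k^k/k!)\,r^{-k}\leq(e/r)^k$. Hence
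\[ \|\Phi_k(v'+iv'')\|\leq\bigl(e(|v'|+|v''|)/r\bigr)^k \]
for real $v'$, $v''$. The series thus converges uniformly on a complex
neighborhood of~$0$, and $\Phi$ is analytic near~$0$.

In normal coordinates at $x$, the metric at $v$ is $Z_v(1)^*Z_v(1)$. We have
$Z_v(1)=Y_v(1)\Phi(v)$ and, by Lemma~\ref{quotient} and~(\ref{scaling}),
\[ \bigl(Y_v(1)^*Y_v(1)\bigr)^{-1}=f_v'(1)=\Phi(v)+d\Phi_v(v). \]
So the metric is given by
\[ \Phi(v)\,\bigl(\Phi(v)+d\Phi_v(v)\bigr)^{-1}\,\Phi(v), \]
which is analytic near $0$. The transition maps between these small normal charts
are isometries of analytic metrics. They commute with the exponential maps, and
so they are analytic. The charts therefore form an analytic atlas in which the
metric is analytic. This proves part~(i).

\subsection{The complex structure}\label{complex}
Our construction follows the description of adapted complex structures
in~\cite{LS,HK}. We first check that the extension of $f_v$ depends analytically
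on $v$.

\begin{lem}\label{joint}
Every $v_0\in TM$ has a neighborhood $V$ such that, for some $r>0$, the function
$(v,\tau)\mapsto f_v(\tau)$ is real analytic on $V\times\Omega_r$.
\end{lem}

\begin{proof}
Use analytic coordinates on $TM$ centered at $v_0$ and an analytic orthonormal
frame of $M$. By the analytic dependence of solutions of differential equations,
there is $r>0$ with the following properties. The matrix $Y_v(t)$ is invertible
for real $|v|<2r$, $|t|<r$, and $f_v(\tau)$ extends to a bounded holomorphic
function of complex $|v|<2r$, $|\tau|<r$.

Let $\chi$ be a conformal map from the unit disc onto $\Omega_r$ with
$\chi(0)=0$, and expand an entry of $f_v(\chi(\zeta))$ as
$\sum a_k(v)\zeta^k$. The $a_k$ are holomorphic on $|v|<2r$, and Cauchy's
estimates give $|a_k|\leq AR^k$ there, for some $A$ and some $R\geq2$. For real
$v$, formula~(\ref{pick}) bounds $f_v$ on compact subsets of $\Omega_r$, uniformly
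in $v$. So for every $\theta\in(1/2,1)$, after enlarging $A$, we have
$|a_k(v)|\leq A\theta^{-k}$ for real $v$.

Let $v=v'+iv''$ with $|v'|<r$ and $0<|v''|<r$. Apply the two-constants theorem to
the function $w\mapsto a_k(v'+wv''/|v''|)$ on the upper half-disc of radius $r$, at
the point $w=i|v''|$. We get
\[ |a_k(v)|\leq A\,\bigl(\theta^{-(1-\epsilon)}R^\epsilon\bigr)^k, \]
where $\epsilon$ depends only on $|v''|/r$ and tends to $0$ with it. Given a
compact subset of the unit disc, choose first $\theta$ close to $1$ and then
$|v''|$ small. The series then converges uniformly in $(v,\zeta)$, which proves the
lemma.
\end{proof}

Write a tangent vector to $TM$ at $v$ as $\xi=(\xi^h,\xi^v)$, in terms of its
horizontal and vertical parts. These are the initial value and derivative of the
corresponding Jacobi field along $t\mapsto\exp(tv)$. On $V$ and for
$\tau\in\Omega_r$, consider the complex vector-valued one-form
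\[ \omega_\tau(\xi)=\xi^h+f_v(\tau)\xi^v. \]
Its kernel $D(\tau)$ is spanned by the vector fields
$W_j(\tau)=(-f_v(\tau)E_j,E_j)$, where $(E_j)$ is the chosen frame.

For small real $\tau$, the differential of the map $v\mapsto\exp(\tau v)$ is
$Y_v(\tau)\,\omega_\tau$. Thus $D(\tau)$ is tangent to the fibers of this map and
\[ \omega_\tau\bigl([W_j(\tau),W_k(\tau)]\bigr)=0. \]
By Lemma~\ref{joint}, the left-hand side is holomorphic in $\tau\in\Omega_r$. It
therefore vanishes at $\tau=i$.

Now $D(i)$ is a globally defined, analytic and involutive distribution of rank $n$
in the complexified tangent bundle of $TM$. It meets its conjugate trivially, since
$\Ima f_v(i)$ is positive definite. Hence it is the bundle of $(0,1)$-vectors of a
complex structure on $TM$.

Finally, let $\gamma$ be a geodesic and $v=t\gamma'(s)$. The parallel field
$\gamma'$ is annihilated by the Jacobi operator along $\tau\mapsto\exp(\tau v)$, so
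$f_v(\tau)\gamma'(s)=\tau\gamma'(s)$. The map $s+it\mapsto t\gamma'(s)$ takes
$\partial_s+i\partial_t$ to $(\gamma'(s),i\gamma'(s))$, and this vector lies in the
kernel of $\omega_i$. So the complex structure is adapted, and part~(ii) is proved.

\subsection{Entropy and topology}\label{topology}
Assume $M$ is closed, and let $n_T(x,y)$ be the number of geodesics of length at
most $T$ from $x$ to $y$. By the area formula and part~(iii),
\begin{equation}\label{count}
\int_Mn_T(x,y)\,dy=\int_{|v|\leq T}|\det d(\exp_x)_v|\,dv\leq c_nT^n,
\end{equation}
where $c_n$ is the volume of the Euclidean unit ball. By Ma\~n\'e's
formula~\cite{Ma}, the topological entropy of the geodesic flow equals
\[ \lim_{T\to\infty}\frac1T\log\int_{M\times M}n_T(x,y)\,dx\,dy. \]
This gives part~(iv).

If $M$ is simply connected, a theorem of Gromov~\cite{Gr} (see~\cite[Ch.~5]{Pa})
provides $c>0$, depending only on the Riemannian manifold $M$, such that
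\[ \sum_{i\leq k}\dim H_i(\Omega M;\mathbb F)\leq n_{ck}(x,y) \]
for all $k\geq1$ and all pairs $x$, $y$ which are not conjugate. Integrating over
$y$ and using~(\ref{count}), we obtain the estimate in part~(v). Polynomial growth
of $H_*(\Omega M;\mathbb Q)$ implies rational ellipticity~\cite[\S33]{FHT}. The
proof of Theorem~\ref{main} is complete.

\subsection{Cohomogeneity one}\label{cohom1}
Assume that a compact Lie group $G$ acts isometrically on $M$ with cohomogeneity
one. Let $\gamma$ be a unit speed geodesic normal to the orbits, let
$\mathfrak h$ be the isotropy algebra at its regular points, and put
$\mathfrak n=\mathfrak g/\mathfrak h$. The orbit through $\gamma(t)$ induces a
quadratic form $P(t)$ on $\mathfrak n$.

Let $t_k$ be the times at which $\gamma$ meets a singular orbit, and let
$\mathfrak n_k$ be the kernel of $P(t_k)$. Through the slice representation,
$\mathfrak n_k$ is the tangent space of the unit normal sphere at $\gamma'(t_k)$,
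and it inherits an inner product. We regard the dual inner product as a quadratic
form $C_k$ on $\mathfrak n^*$.

\begin{prop}\label{formula}
There is a positive semidefinite quadratic form $B$ on $\mathfrak n^*$ such that
\[ P(t)^{-1}=B+\sum_k\frac{C_k}{(t-t_k)^2}. \]
\end{prop}

\begin{proof}
We may assume that $\gamma(0)$ is regular. Restricting the Killing fields to
$\gamma$, we obtain a matrix solution $Y(t):\mathfrak n\to\gamma'(t)^\perp$ of the
Jacobi equation with $Y^*Y=P$. The matrix $Y^*Y'$ is symmetric, since it represents
the second fundamental form of the orbits. Let $f=Y^{-1}Z$ be as in
Lemma~\ref{quotient}. Then $f'=P^{-1}$ near $0$.

By part~(i) of Theorem~\ref{main}, $Y$ and $Z$ are analytic on $\R$. Hence $f$ is
meromorphic on a neighborhood of $\R$ in $\C$, with poles at most at the $t_k$, and
$f'=P^{-1}$ at all regular times. By the identity theorem, this function agrees with
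the extension to $\C\setminus\R$ given by~(\ref{pick}). So
(\ref{nevanlinna}) applies to $\langle fa,a\rangle$ for each $a\neq0$. This yields
the stated expansion, with some $B\geq0$ and with the coefficients
\[ \lim_{t\to t_k}(t-t_k)^2P(t)^{-1}. \]

To compute this limit, note that
$Y(t)X=(t-t_k)Y'(t_k)X+O((t-t_k)^2)$ for $X\in\mathfrak n_k$. Here $Y'(t_k)X$ is the
image of $\gamma'(t_k)$ under the slice action of $X$, and it is orthogonal to the
image of $Y(t_k)$. Choose a complement of $\mathfrak n_k$ in $\mathfrak n$, and
rescale the vectors of $\mathfrak n_k$ by $(t-t_k)^{-1}$. Then $P(t)$ converges to a
positive definite block diagonal form, whose block on $\mathfrak n_k$ is the inner
product of the unit normal sphere. Inverting, we see that the limit is $C_k$.
\end{proof}

\subsection{The remaining statements}

\subsubsection{Proof of Theorem~\ref{sym}}
The Cheeger deformations are Hilbert quotients by subsection~\ref{cheeger}.
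Conversely, assume that the given metric is a Hilbert quotient.

In case~(a), write it as $dt^2+\varphi(t)^2g_{S^{n-1}}$. Every $C_k$ is the dual
of $g_{S^{n-1}}$. On $\R^n$ the only singular time is $0$. On $S^n$ the singular
times are $k\pi\rho$, for $k\in\mathbb Z$ and some $\rho>0$. Since
\[ \sum_{k\in\mathbb Z}\frac1{(t-k\pi\rho)^2}=\frac1{\rho^2\sin^2(t/\rho)}, \]
Proposition~\ref{formula} gives~(\ref{rot}) with $\beta\geq0$.

In case~(b), the singular times are $k\pi\rho/2$ for some $\rho>0$, and $C_k$ is
alternately $e_1\otimes e_1$ and $e_2\otimes e_2$. In the same way, we
obtain~(\ref{tor}) with $B\geq0$.

In case~(c), if two of the principal moments of inertia agree, then the metric is
invariant under a standard $2$-torus and we are in case~(b). Otherwise, the
rotation about the middle axis is a linearly unstable equilibrium of Euler's
equations. So the differential of the geodesic flow grows exponentially along the
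corresponding geodesic. On the other hand, every Jacobi field is the sum of one
which vanishes at $0$ and one which vanishes at a nearby time. By part~(iii) of
Theorem~\ref{main}, it grows at most linearly. The Jacobi equation and the
boundedness of the curvature give the same bound for its derivative, and this is a
contradiction.

\subsubsection{Proof of Corollary~\ref{bipolar}}
For $\beta>-1$, consider the metric
\[ g_\beta=dt^2+\frac{\sin^2t}{1+\beta\sin^2t}\,d\theta^2 \]
on $S^2$. Its dual is the dual round metric plus
$\beta\,\partial_\theta\otimes\partial_\theta$. So $g_\beta$ is analytic, and it
converges smoothly to the round metric as $\beta\to0$. For small $|\beta|$, every
bipolar tree has a model by Proposition~\ref{nearly-round}. For $\beta<0$, the
metric violates the condition $B\geq0$ of Proposition~\ref{formula}, so it is not a
Hilbert quotient.

\subsubsection{Proof of Corollary~\ref{low}}
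Paternain and Petean~\cite{PP} proved that a closed simply connected $4$-manifold
with a smooth metric of zero topological entropy is homeomorphic to
\[ S^4,\quad\C P^2,\quad S^2\times S^2\quad\text{or}\quad\C P^2\#\pm\C P^2. \]
They also proved that such a $5$-manifold is diffeomorphic to $S^5$,
$S^2\times S^3$, $\SU3/\SO3$ or the nontrivial $S^3$-bundle over $S^2$. All of these
are biquotients~\cite{DV}, so the corollary follows from part~(iv) of
Theorem~\ref{main}.

\end{document}
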